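\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bv}[1]{\mathbf{#1}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\At}{\tilde{\mathbf{A}}}
\newcommand{\Dlin}{D_{\mathrm{lin}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\supp}{supp}

\title{Optimal Linear Dimensionality Reduction for $k$-Means Clustering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many dimensions a linear sketch needs in order to preserve the cost of every $k$-means clustering to within $1\pm\epsilon$. For all $k\ge2$ and $\epsilon<1/2$, the answer is
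\[
\Theta\left(\min\left\{\frac{\sqrt{k\log k}}{\epsilon},\ \frac{\log k}{\epsilon^2}\right\}\right).
\]
The best previous upper bounds were $\lceil k/\epsilon\rceil$, due to Cohen, Elder, Musco, Musco and Persu, and $O(\log(k/\epsilon)/\epsilon^2)$, due to Makarychev, Makarychev and Razenshteyn. We improve both.

The first term is attained by a partial SVD together with a random projection of its residual. The second is attained obliviously, by any distribution with the Johnson--Lindenstrauss moment property, including sparse ones. Our lower bound also holds for nonlinear sketches whenever $k\log k\le\epsilon^{-2}$. Combined with known results, it settles the nonlinear problem outside a narrow range around $k=\epsilon^{-2}$.
\end{abstract}

\section{Introduction}

A common first step in clustering high dimensional data is to replace the data matrix $\bv A\in\R^{n\times d}$ by a \emph{sketch} $\At\in\R^{n\times m}$ with far fewer columns. If each partition of the rows into $k$ clusters has nearly the same $k$-means cost in both matrices, then any clustering algorithm can be run on $\At$ instead. We ask how small $m$ can be as a function of $k$ and the error $\epsilon$.

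Building on \cite{BZD10,FSS13}, Cohen, Elder, Musco, Musco and Persu \cite{CEMMP15} proved that the top $\lceil k/\epsilon\rceil$ singular directions suffice, and that the truncated SVD cannot do with fewer. They also obtained a $(9+\epsilon)$ approximation from a random projection to $O(\log k/\epsilon^2)$ dimensions, and asked whether the $9$ could be reduced. Makarychev, Makarychev and Razenshteyn \cite{MMR19} reached $1+\epsilon$ with $O(\log(k/\epsilon)/\epsilon^2)$ dimensions; see also \cite{BBCGS19,CW22}. To our knowledge this is still the best oblivious bound (see the recent account in \cite{DK26}), and the best bound of any kind that is independent of $n$ and $d$ is
\begin{equation}\label{eq:old}
O\left(\min\left\{k/\epsilon,\ \log(k/\epsilon)/\epsilon^2\right\}\right).
\end{equation}

As observed in \cite{MMR19}, clustering $k+1$ points amounts to measuring their pairwise distances, so the Johnson--Lindenstrauss (JL) lower bounds of \cite{LN17,AK17} apply. These match \eqref{eq:old} when $k$ is much larger than $\epsilon^{-2}$. Jain \cite{Jain26} recently showed that they are tight for distance preservation. For $k\le\epsilon^{-2}$, however, they give only $\Omega(k)$.

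\subsection{Big Picture}

The $\lceil k/\epsilon\rceil$ bound preserves the cost of \emph{every} rank $k$ projection, and for that task it is optimal up to a constant (Section~\ref{sec:application}). The projections that come from clusterings are special: they are spanned by $k$ vectors with disjoint supports. We show that a random map distorts all such projections about as much as it distorts $k$ fixed vectors. This is already enough to remove the $\log(1/\epsilon)$ from the oblivious bound. It gives much more when the random map is applied only to the part of $\bv A$ that the SVD discards, because no clustering can capture much of that part.

\subsection{Results}

Let $D(k,\epsilon)$ be the least $m$ such that every matrix has an $m$ column sketch preserving all $k$-clustering costs with error $\epsilon$. As in \cite{CEMMP15}, a fixed additive offset is allowed (Definition~\ref{def:sketch}). Let $\Dlin(k,\epsilon)$ be the same quantity for \emph{linear} sketches $\At=\bv{AR}$, where $\bv R$ may depend on $\bv A$ in any way. Projection onto singular vectors, random projection and feature selection are all linear.

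\begin{theorem}\label{thm:main}
For all $k\ge2$ and $0<\epsilon<1/2$,
\[
\Dlin(k,\epsilon)=\Theta\left(\min\left\{\frac{\sqrt{k\log k}}{\epsilon},\frac{\log k}{\epsilon^2}\right\}\right),
\qquad
D(k,\epsilon)=\Omega\left(\min\left\{\frac{\sqrt{k\log k}}{\epsilon},\frac{\log(2+\epsilon^2k)}{\epsilon^2}\right\}\right).
\]
The upper bound is attained with no additive offset by a randomized polynomial time algorithm.
\end{theorem}

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.45}
\begin{tabular}{|l|c|c|c|c|}
\hline
&\multicolumn{2}{c|}{\textbf{Previous Work}}&\multicolumn{2}{c|}{\textbf{This Paper}}\\
\hline
\textbf{Setting}&\textbf{Ref.}&\textbf{Dimensions}&\textbf{Thm}&\textbf{Dimensions}\\
\hline
Data dependent&\cite{CEMMP15}&$\lceil k/\epsilon\rceil$&\ref{thm:hybrid}&$O(k+\sqrt{k\log k}/\epsilon)$\\
\hline
Oblivious&\cite{MMR19}&$O(\log(k/\epsilon)/\epsilon^2)$&\ref{thm:oblivious}&$O(\log k/\epsilon^2)$\\
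\hline
Any sketch, $k\log k\le\epsilon^{-2}$&\cite{LN17,AK17}&$\Omega(k)$&\ref{thm:lower}&$\Omega(\sqrt{k\log k}/\epsilon)$\\
\hline
Linear, $k\le\epsilon^{-2}\log k$&\cite{LN17,AK17}&$\Omega(\min\{k,\frac{\log(2+\epsilon^2k)}{\epsilon^2}\})$&\ref{thm:lower}&$\Omega(\sqrt{k\log k}/\epsilon)$\\
\hline
\end{tabular}
\caption{Upper and lower bounds for preserving all $k$-means costs with error $\epsilon$.}
\label{tab:results}
\end{table}

Table~\ref{tab:results} lists the individual bounds. The gain over \eqref{eq:old} is a factor of order $\sqrt{k/\log k}$ for $k\le1/\epsilon$. At $k=1/\epsilon$, for example, the dimension drops from $\epsilon^{-2}$ to $\epsilon^{-3/2}\sqrt{\log(1/\epsilon)}$.

The construction behind this gain, principal components followed by a JL map on the residual, is not new. B{\l}asiok and Tsourakakis \cite{BT16} proposed it for preserving pairwise distances. Removing the top of the spectrum to turn a $1/\epsilon^2$ rate into $1/\epsilon$ is also the idea behind the trace estimator Hutch++ \cite{MMMW21}. Our contribution is a guarantee over all clusterings at once, and a proof that it is optimal.

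Our oblivious result has exactly the dimension of the $(9+\epsilon)$ theorem of \cite{CEMMP15}, with error $1+\epsilon$. It improves the dimension in \cite{MMR19} when $k=\epsilon^{-o(1)}$. It also needs no sub-Gaussian tail assumption, so it covers sparse JL matrices. Unlike \cite{MMR19}, we treat only $k$-means and not other powers of the distance.

Theorem~\ref{thm:main} shows that nonlinear sketches gain at most a constant factor when $k\log k\le\epsilon^{-2}$, and when $k\ge\epsilon^{-2-\beta}$ for any fixed $\beta>0$. In between, we determine $D(k,\epsilon)$ only up to a factor $O(\log(1/\epsilon))$. All of our lower bounds concern preserving every clustering's cost, rather than the optimal cost alone.

\subsection{Road Map}
\begin{description}
\item[Section \ref{sec:prelim}] Fix notation and state the published results that we use.
\item[Section \ref{sec:sketches}] Define clustering-cost preserving sketches and outline the approach.
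\item[Section \ref{sec:hybrid}] Prove the $O(k+\sqrt{k\log k}/\epsilon)$ upper bound.
\item[Section \ref{sec:oblivious}] Prove the oblivious $O(\log k/\epsilon^2)$ upper bound.
\item[Section \ref{sec:lower}] Prove the lower bounds and deduce Theorem~\ref{thm:main}. Two probabilistic lemmas are proved in the appendices.
\end{description}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

The rows of $\bv A$ are written as column vectors $\bv a_1,\dots,\bv a_n$, and likewise for other matrices. The best rank $k$ approximation of $\bv A$ is $\bv A_k$. For an orthogonal projection $\bv P\in\R^{n\times n}$, put $\cost_{\bv A}(\bv P)=\norm{\bv A-\bv{PA}}_F^2$. If $\rank\bv P\le k$, then $\cost_{\bv A}(\bv P)\ge\norm{\bv A-\bv A_k}_F^2$. For a random variable $X$, let $\norm{X}_{L^p}=(\E|X|^p)^{1/p}$. The symbols $O$, $\Omega$ and $\Theta$ hide only absolute constants.

\subsection{$k$-Means and Disjoint Projections}

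Call $\bv P$ a \emph{disjoint projection} if $\bv P=\sum_\ell\bv q_\ell\bv q_\ell^\top$ for unit vectors $\bv q_\ell$ with pairwise disjoint supports. A \emph{$k$-clustering} is a partition of $[n]$ into nonempty sets $C_1,\dots,C_k$. We identify it with the disjoint projection given by $\bv q_\ell=\bv 1_{C_\ell}/\sqrt{|C_\ell|}$. Then $\bv{PA}$ replaces each row by the mean of its cluster, so the $k$-means cost is
\begin{equation}\label{eq:cost}
\cost_{\bv A}(\bv P)=\norm{\bv A}_F^2-\norm{\bv{PA}}_F^2=\norm{\bv A}_F^2-\sum_{\ell=1}^k\frac1{|C_\ell|}\Big\|\sum_{i\in C_\ell}\bv a_i\Big\|_2^2 .
\end{equation}
The matrix of a $k$-clustering is symmetric and nonnegative, its rows sum to $1$, and $\sum_{i,j}P_{ij}^2=k$. Hence, for any $\bv B$ and any symmetric $\bv E$,
\begin{equation}\label{eq:pairs}
\tr\big((\bv I-\bv P)\bv{BEB}^\top\big)=\frac12\sum_{i,j}P_{ij}\,(\bv b_i-\bv b_j)^\top\bv E(\bv b_i-\bv b_j).
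\end{equation}

\subsection{Known Results}

A \emph{dense JL matrix} is a matrix $\bv G\in\R^{d\times m}$ whose entries are independent and either all uniform on $\pm1/\sqrt m$ or all $N(0,1/m)$.

\begin{fact}[Matrix deviation, {\cite[Theorem 1.4]{LMPV17}}]\label{fact:dev}
Let $\bv G$ be a dense JL matrix and let $\mathcal X$ be a subset of the unit ball of $\R^d$. Put $\gamma(\mathcal X)=\E\sup_{\bv x\in\mathcal X}|\ip{\bv x,\bv g}|$, where $\bv g\sim N(0,\bv I)$. For $u\ge0$, with probability at least $1-e^{-u^2}$,
\[
\sup_{\bv x\in\mathcal X}\big|\norm{\bv G^\top\bv x}_2-\norm{\bv x}_2\big|=O\big((\gamma(\mathcal X)+u)/\sqrt m\big).
\]
\end{fact}

\begin{fact}[Hanson--Wright, \cite{RV13}]\label{fact:hw}
Let $\bv G$ be a dense JL matrix and $\bv T\in\R^{n\times d}$. For $u\ge0$, with probability at least $1-2e^{-u}$,
\[
\big|\norm{\bv{TG}}_F^2-\norm{\bv T}_F^2\big|=O\big(\norm{\bv T^\top\bv T}_F\sqrt{u/m}+\norm{\bv T}_2^2\,u/m\big).
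\]
\end{fact}

\begin{fact}[JL lower bound, \cite{LN17,AK17}; see \cite{Jain26}]\label{fact:jl}
For $k\ge2$ and $0<\epsilon<1/2$, there are $k$ points in $\R^k$ such that every map to $\R^m$ preserving their squared distances to within $1\pm\epsilon$ has $m=\Omega(\min\{k,\epsilon^{-2}\log(2+\epsilon^2k)\})$.
\end{fact}

\section{Clustering-Cost Preserving Sketches}\label{sec:sketches}

We use the projection-cost preserving sketches of \cite{FSS13,CEMMP15}, restricted to clusterings.

\begin{definition}\label{def:sketch}
$\At\in\R^{n\times m}$ is a \emph{$(k,\epsilon)$-sketch} of $\bv A\in\R^{n\times d}$ if there is an offset $c\ge0$ such that every $k$-clustering $\bv P$ satisfies
\[
(1-\epsilon)\cost_{\bv A}(\bv P)\le\cost_{\At}(\bv P)+c\le(1+\epsilon)\cost_{\bv A}(\bv P).
\]
\end{definition}

\subsection{Application to Approximate Clustering}\label{sec:application}

Let $\bv P^*$ be an optimal clustering of $\bv A$, and let $\tilde{\bv P}$ be a $\gamma$-approximate clustering of a $(k,\epsilon)$-sketch. As in \cite[Lemma 3]{CEMMP15},
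\[
(1-\epsilon)\cost_{\bv A}(\tilde{\bv P})\le\cost_{\At}(\tilde{\bv P})+c\le\gamma\big(\cost_{\At}(\bv P^*)+c\big)\le\gamma(1+\epsilon)\cost_{\bv A}(\bv P^*).
\]
So the sketch can be passed to any exact or approximate algorithm.

The restriction to clusterings is what allows us to go below $k/\epsilon$. To see this, let $\epsilon\le1/4$ and $K=\lfloor k/(2\epsilon)\rfloor$, and let $\bv A$ be $\bv I_K$ followed by $k$ zero rows. Suppose $\At$ has at most $K-k$ columns. Some rank $k$ projection $\bv P_1$ supported on the first $K$ coordinates then has $\bv P_1\At=\bv 0$. Let $\bv P_2$ project onto the last $k$ coordinates. The two costs on $\bv A$ are $K-k$ and $K$, but $\cost_{\At}(\bv P_1)\ge\cost_{\At}(\bv P_2)$. Preserving both would require $(1+\epsilon)(K-k)\ge(1-\epsilon)K$, which is false.

\subsection{Our Approach}

By \eqref{eq:cost}, the cost of a clustering is a fixed quantity minus its \emph{gain} $\norm{\bv{PA}}_F^2$. Normalize so that $\norm{\bv A-\bv A_k}_F=1$, and let $\bv T$ be what remains after removing the top $k+m$ singular directions. Every gain on $\bv T$ is at most $k/m$. The SVD sketch discards these gains, which is why it needs $m\approx k/\epsilon$.

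We estimate them instead, using $m$ further random coordinates. Lemma~\ref{lem:gain} shows that this changes the \emph{square root} of every gain by $O(\sqrt{\log k/m})$. The gain itself therefore changes by about
\[
\sqrt{k/m}\cdot\sqrt{\log k/m}=\sqrt{k\log k}/m .
\]

For the lower bounds we use data that is symmetric about the origin. We compare clusterings that differ only in a choice of signs, which cancels both the offset and the even part of the sketching map. What remains is a bound on $\lfloor k/2\rfloor$ disjoint blocks of the matrix of inner product errors. We then show that if the sketch has low rank, some choice of blocks violates this bound.

\section{SVD with a Randomly Projected Residual}\label{sec:hybrid}

\begin{theorem}\label{thm:hybrid}
Let $k\ge2$, $0<\delta\le1/2$, $L=\ln(k/\delta)$ and $\tau=\norm{\bv A-\bv A_k}_F^2$. Let $\bv Z$ have orthonormal columns, and suppose that $\bv T=\bv A-\bv{AZZ}^\top$ satisfies
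\begin{equation}\label{eq:Z}
\norm{\bv T}_F^2\le\alpha\tau\qquad\text{and}\qquad\norm{\bv T}_2^2\le\alpha\tau/m .
\end{equation}
Let $\bv G\in\R^{d\times m}$ be a dense JL matrix and set $\At=[\,\bv{AZ},\ \bv{TG}\,]$. With probability at least $1-\delta$, every disjoint projection $\bv P$ of rank at most $k$ satisfies
\[
\big|\cost_{\At}(\bv P)-\cost_{\bv A}(\bv P)\big|\le O\left(\alpha\,\frac{\sqrt{kL}+L}{m}\right)\tau .
\]
In particular, every $\bv A$ has a linear $(k,\epsilon)$-sketch with $c=0$ and $O(k+\sqrt{k\log k}/\epsilon)$ columns.
\end{theorem}

The proof rests on the following lemma, in which the dimension $d$ and the number of rows play no role.

\begin{lemma}\label{lem:gain}
Let $\bv T\in\R^{n\times d}$ be any fixed matrix, and let $k,\delta,L,\bv G$ be as above. With probability at least $1-\delta/2$, every disjoint projection $\bv P$ of rank at most $k$ satisfies
\[
\big|\norm{\bv{PTG}}_F-\norm{\bv{PT}}_F\big|\le O\big(\sqrt{L/m}\big)\norm{\bv T}_F .
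\]
\end{lemma}

The idea is to give each possible cluster an error budget equal to its share of $\norm{\bv T}_F^2$, plus $1/k$. The budgets of $k$ disjoint clusters sum to at most $2$. The extra $1/k$ prevents small clusters from profiting from rare large deviations.

\begin{proof}
Assume $\norm{\bv T}_F=1$ and put $w_i=\norm{\bv t_i}_2^2$. For a unit vector $\bv q\in\R^n$ define
\[
\omega(\bv q)=\frac1k+\sum_{i\in\supp\bv q}w_i,
\qquad\text{and let}\qquad
\mathcal X=\left\{\frac{\bv T^\top\bv q}{\sqrt{\omega(\bv q)}}:\norm{\bv q}_2=1\right\}.
\]
By Cauchy--Schwarz, $\norm{\bv T^\top\bv q}_2\le\sum_i|q_i|\sqrt{w_i}\le\sqrt{\omega(\bv q)}$. So $\mathcal X$ lies in the unit ball.

We next bound $\gamma(\mathcal X)$. Write $\ip{\bv t_i,\bv g}=\sqrt{w_i}\,\xi_i$, where the $\xi_i$ are standard Gaussians, not necessarily independent. Let $\lambda=2\ln k$ and $W=\sum_iw_i(\xi_i^2-\lambda)_+$. Since $\Pr(\xi_i^2>u)\le e^{-u/2}$, we have $\E W\le2e^{-\lambda/2}=2/k$. For every unit $\bv q$, Cauchy--Schwarz gives
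\[
\ip{\bv T^\top\bv q,\bv g}^2\le\sum_{i\in\supp\bv q}w_i\xi_i^2\le\lambda\sum_{i\in\supp\bv q}w_i+W\le(\lambda+kW)\,\omega(\bv q).
\]
Thus $\gamma(\mathcal X)^2\le\E(\lambda+kW)\le2\ln k+2$.

Apply Fact~\ref{fact:dev} with $u^2=\ln(2/\delta)$. With probability at least $1-\delta/2$, every unit $\bv q$ satisfies
\[
\big|\norm{\bv G^\top\bv T^\top\bv q}_2-\norm{\bv T^\top\bv q}_2\big|\le\Delta\sqrt{\omega(\bv q)},\qquad\Delta=O\big(\sqrt{L/m}\big).
\]
Now let $\bv P=\sum_\ell\bv q_\ell\bv q_\ell^\top$ be a disjoint projection of rank at most $k$, so that $\sum_\ell\omega(\bv q_\ell)\le2$. The numbers $\norm{\bv{PTG}}_F$ and $\norm{\bv{PT}}_F$ are the Euclidean norms of the sequences $(\norm{\bv G^\top\bv T^\top\bv q_\ell}_2)_\ell$ and $(\norm{\bv T^\top\bv q_\ell}_2)_\ell$. By the triangle inequality they differ by at most $\sqrt2\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hybrid}]
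The Pythagorean theorem gives $\cost_{\bv A}=\cost_{\bv{AZ}}+\cost_{\bv T}$, and by construction $\cost_{\At}=\cost_{\bv{AZ}}+\cost_{\bv{TG}}$. Therefore
\begin{equation}\label{eq:twoerrors}
\cost_{\At}(\bv P)-\cost_{\bv A}(\bv P)=\big(\norm{\bv{TG}}_F^2-\norm{\bv T}_F^2\big)-\big(\norm{\bv{PTG}}_F^2-\norm{\bv{PT}}_F^2\big).
\end{equation}
By \eqref{eq:Z}, $\norm{\bv T^\top\bv T}_F\le\norm{\bv T}_2\norm{\bv T}_F\le\alpha\tau/\sqrt m$. Fact~\ref{fact:hw} with $u=\ln(4/\delta)\le2L$ then bounds the first difference in absolute value by $O(\alpha\tau L/m)$, with probability at least $1-\delta/2$.

For the second difference, note that $\norm{\bv{PT}}_F^2\le k\norm{\bv T}_2^2\le\alpha\tau k/m$. On the event of Lemma~\ref{lem:gain}, we have $|\norm{\bv{PTG}}_F-\norm{\bv{PT}}_F|\le\Delta'$ for all $\bv P$, where $\Delta'=O(\sqrt{\alpha\tau L/m})$. So the second difference is at most
\[
\Delta'\big(2\norm{\bv{PT}}_F+\Delta'\big)=O\big(\alpha\tau(\sqrt{kL}+L)/m\big)
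\]
in absolute value. This proves the error bound.

For the last claim, let $\bv Z$ consist of the top $k+m$ right singular vectors of $\bv A$, or all of them if there are fewer. Then \eqref{eq:Z} holds with $\alpha=1$, because $m\sigma_{k+m+1}^2\le\sum_{i>k}\sigma_i^2=\tau$. Take $\delta=1/2$, so that $L\le k$. Since $\tau\le\cost_{\bv A}(\bv P)$, some $m=O(\sqrt{k\log k}/\epsilon)$ gives relative error $\epsilon$. The sketch has at most $k+2m$ columns, and it equals $\bv{AR}$ for $\bv R=[\,\bv Z,\ (\bv I-\bv{ZZ}^\top)\bv G\,]$.
\end{proof}

An exact SVD is not needed. Let $\bv Z$ be an orthonormal basis for the row span of $\bv{\Pi A}$, where $\bv\Pi$ is a Gaussian matrix with $2(k+m)$ rows. Theorems 10.5 and 10.6 of \cite{HMT11} give $\E\norm{\bv T}_F=O(\sqrt\tau)$ and $\E\norm{\bv T}_2=O(\sigma_{k+m+1}+\sqrt{\tau/(k+m)})$. So \eqref{eq:Z} holds with $\alpha=O(1)$ with probability $0.99$. The whole sketch then takes two passes over $\bv A$ and $O((\mathrm{nnz}(\bv A)+n)(k+m)+d(k+m)^2)$ time.

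Theorem~\ref{thm:hybrid} also applies beyond $k$-means. Nonnegative orthonormal vectors have disjoint supports, so it covers rank $k$ approximation with a nonnegative orthonormal basis.

\section{Oblivious Projection to $O(\log k/\epsilon^2)$ Dimensions}\label{sec:oblivious}

Following Kane and Nelson \cite{KN14}, a random $\bv R\in\R^{d\times m}$ has the \emph{$(\epsilon,\delta,p)$-JL moment property} if $\E\big|\norm{\bv R^\top\bv x}_2^2-1\big|^p\le\epsilon^p\delta$ for every unit vector $\bv x$.

\begin{theorem}\label{thm:oblivious}
Suppose that $\bv R$ has the $(\epsilon/12,\delta/k^2,p)$-JL moment property for some $p\ge2$. For every $\bv A$, with probability at least $1-\delta$, $\bv{AR}$ is a $(k,\epsilon)$-sketch of $\bv A$ with $c=0$.
\end{theorem}

Dense JL matrices with $m=O(\log(k/\delta)/\epsilon^2)$ columns have this property, with $p=\Theta(\log(k/\delta))$. So do the sparse matrices of \cite{KN14} with the same $m$. The latter can be applied in time $O(\mathrm{nnz}(\bv A)\log(k/\delta)/\epsilon)$.

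We split $\bv A$ along its optimal clustering, as in \cite[Theorem 19]{CEMMP15}. That proof loses a factor $9$ by applying the triangle inequality to the two parts. We expand the error exactly and bound each term by a random variable that does not depend on the clustering. The key step is the use of H\"older's inequality on the last term.

\begin{proof}
Let $\bv E=\bv{RR}^\top-\bv I$ and $\eta=(\epsilon/12)(\delta/k^2)^{1/p}$. Define $f(\bv x,\bv y)=|\bv x^\top\bv{Ey}|/(\norm{\bv x}_2\norm{\bv y}_2)$, with $f=0$ if either vector is zero. For unit $\bv x$ and $\bv y$, polarization gives, as in \cite{KN14},
\begin{equation}\label{eq:polar}
\norm{f(\bv x,\bv y)}_{L^p}\le\tfrac{\eta}{4}\big(\norm{\bv x+\bv y}_2^2+\norm{\bv x-\bv y}_2^2\big)=\eta .
\end{equation}
By scaling, $\norm{f(\bv x,\bv y)}_{L^p}\le\eta$ for all fixed $\bv x,\bv y$.

Let $\bv P^*$ be an optimal $k$-clustering of $\bv A$, with centers $\bv c_1,\dots,\bv c_k$. Put $\bv B=\bv P^*\bv A$ and $\bv T=\bv A-\bv B$, so that every $\bv b_i$ is one of the centers. Let $w_i=\norm{\bv t_i}_2^2/\norm{\bv T}_F^2$, or $w_i=1/n$ if $\bv T=\bv 0$. With $\phi_i=\max_vf(\bv b_i-\bv c_v,\bv t_i)$, define
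\begin{align*}
F_1&=\max_{u,v}f(\bv c_u-\bv c_v,\bv c_u-\bv c_v),&
F_2&=\Big(\sum_iw_i\phi_i^2\Big)^{1/2},\\
F_3&=\sum_iw_if(\bv t_i,\bv t_i),&
F_4&=\Big(\sum_{i,j}w_iw_jf(\bv t_i,\bv t_j)^p\Big)^{1/p}.
\end{align*}
Bound each maximum of $p$-th powers by their sum, and use \eqref{eq:polar} and Jensen's inequality. This gives
\begin{equation}\label{eq:Fmoments}
\norm{F_1}_{L^p}\le k^{2/p}\eta,\qquad\norm{F_2}_{L^p}\le k^{1/p}\eta,\qquad\norm{F_3}_{L^p}\le\eta,\qquad\norm{F_4}_{L^p}\le\eta .
\end{equation}

Now let $\bv P$ be any $k$-clustering, and write $\bv Y=\bv I-\bv P$ and $\Phi=\cost_{\bv A}(\bv P)$. Optimality of $\bv P^*$ gives $\norm{\bv T}_F^2\le\Phi$. Hence $\norm{\bv{YB}}_F\le\norm{\bv{YA}}_F+\norm{\bv T}_F\le2\sqrt\Phi$, and \eqref{eq:pairs} with the identity in place of $\bv E$ shows that
\begin{equation}\label{eq:Bspread}
\sum_{i,j}P_{ij}\norm{\bv b_i-\bv b_j}_2^2\le8\Phi .
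\end{equation}
The error to be bounded is
\[
\cost_{\bv{AR}}(\bv P)-\Phi=\tr(\bv{YBEB}^\top)+2\tr(\bv{YBET}^\top)+\tr(\bv{TET}^\top)-\tr(\bv{PTET}^\top).
\]

By \eqref{eq:pairs} and \eqref{eq:Bspread}, the first term is at most $4F_1\Phi$ in absolute value. The third is at most $F_3\Phi$ directly.

For the second term, row $i$ of $\bv{YB}$ is $\sum_jP_{ij}(\bv b_i-\bv b_j)$. By Cauchy--Schwarz and \eqref{eq:Bspread},
\[
|\tr(\bv{YBET}^\top)|\le\sum_{i,j}P_{ij}\norm{\bv b_i-\bv b_j}_2\norm{\bv t_i}_2\,\phi_i\le\sqrt{8\Phi}\cdot\norm{\bv T}_FF_2\le2\sqrt2\,F_2\Phi .
\]

For the fourth term, write $f_{ij}=f(\bv t_i,\bv t_j)$. H\"older's inequality with exponents $p$, $p$ and $p/(p-2)$ gives
\[
\sum_{i,j}P_{ij}\sqrt{w_iw_j}\,f_{ij}\le\Big(\sum_{i,j}w_iw_jf_{ij}^p\Big)^{1/p}\Big(\sum_{i,j}P_{ij}^2\Big)^{1/p}\Big(\sum_{i,j}P_{ij}\sqrt{w_iw_j}\Big)^{1-2/p}.
\]
The first factor is $F_4$ and the second is $k^{1/p}$. The third is at most $1$, since $\bv P$ is a projection and $(\sqrt{w_i})_i$ is a unit vector. Therefore $|\tr(\bv{PTET}^\top)|\le k^{1/p}F_4\Phi$.

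Altogether, $|\cost_{\bv{AR}}(\bv P)-\Phi|\le F\Phi$ for all $\bv P$ simultaneously, where
\[
F=4F_1+4\sqrt2F_2+F_3+k^{1/p}F_4 .
\]
By \eqref{eq:Fmoments}, $\norm{F}_{L^p}\le12k^{2/p}\eta=\epsilon\delta^{1/p}$. Markov's inequality gives $\Pr(F>\epsilon)\le\delta$.
\end{proof}

\section{Matching Lower Bounds}\label{sec:lower}

\begin{theorem}\label{thm:lower}
For all $k\ge2$ and $0<\epsilon<1/2$,
\[
D(k,\epsilon)=\Omega\left(\min\left\{\frac{\sqrt{k\log k}}{\epsilon},\frac1{\epsilon^2}\right\}\right),
\qquad
\Dlin(k,\epsilon)=\Omega\left(\min\left\{\frac{\sqrt{k\log k}}{\epsilon},\frac{\log(1/\epsilon)}{\epsilon^2}\right\}\right).
\]
\end{theorem}

\subsection{Reduction to Blocks of an Error Matrix}

Let $1\le h\le k/2$ be an integer and let $N$ be a multiple of $h$. Given vectors $\bv x_1,\dots,\bv x_N$ and $\bv y_1,\dots,\bv y_N$, their \emph{symmetric instance} is the matrix $\bv A$ with the $4N$ rows $\pm\bv x_i$, $\pm\bv y_j$ and $k-2h$ further zero rows.

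Let $\At$ be any sketch of $\bv A$. Write its rows for $\pm\bv x_i$ as $\bv u_i\pm\tilde{\bv x}_i$, and its rows for $\pm\bv y_j$ as $\bv v_j\pm\tilde{\bv y}_j$. The \emph{error matrix} $\bv M\in\R^{N\times N}$ has entries
\[
M_{ij}=\ip{\tilde{\bv x}_i,\tilde{\bv y}_j}-\ip{\bv x_i,\bv y_j}.
\]
For $S,J\subseteq[N]$, let $\norm{\bv M}_{S,J}$ be the maximum of $\sum_{i\in S,j\in J}\sigma_iM_{ij}\sigma'_j$ over $\sigma_i,\sigma'_j\in[-1,1]$. The maximum is attained at signs, and it does not decrease when $S$ or $J$ grows.

\begin{lemma}\label{lem:blocks}
Let $\At$ be a $(k,\epsilon)$-sketch of a symmetric instance $\bv A$. Let $S_1,\dots,S_h\subseteq[N]$ be pairwise disjoint, let $J_1,\dots,J_h\subseteq[N]$ be pairwise disjoint, and suppose all these sets have size at most $N/h$. Then
\[
\sum_{\ell=1}^h\norm{\bv M}_{S_\ell,J_\ell}\le\frac{\epsilon N}{2h}\norm{\bv A}_F^2 .
\]
\end{lemma}

\begin{proof}
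By enlarging the sets, we may assume that both families partition $[N]$ into parts of size $N/h$. Given signs $\sigma,\sigma'\in\{\pm1\}^N$, define a $k$-clustering $\bv P(\sigma,\sigma')$ as follows. For each $\ell$, one cluster consists of the rows $\sigma_i\bv x_i$ with $i\in S_\ell$ and $\sigma'_j\bv y_j$ with $j\in J_\ell$. A second cluster consists of the opposite rows. Each of the $k-2h$ extra rows is a singleton.

Put $\bv p_\ell=\sum_{i\in S_\ell}\sigma_i\tilde{\bv x}_i$ and $\bv p'_\ell=\sum_{j\in J_\ell}\sigma'_j\tilde{\bv y}_j$. In $\At$, the two clusters for $\ell$ have row sums $\bv z_\ell\pm(\bv p_\ell+\bv p'_\ell)$, where $\bv z_\ell$ does not depend on the signs. Each has $2N/h$ rows, so together they contribute $(h/N)(\norm{\bv z_\ell}_2^2+\norm{\bv p_\ell+\bv p'_\ell}_2^2)$ to the sum in \eqref{eq:cost}. Hence
\[
\cost_{\At}(\bv P(\sigma,-\sigma'))-\cost_{\At}(\bv P(\sigma,\sigma'))=\frac{4h}{N}\sum_\ell\ip{\bv p_\ell,\bv p'_\ell}.
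\]
The same identity holds for $\bv A$, with $\bv x_i,\bv y_j$ in place of $\tilde{\bv x}_i,\tilde{\bv y}_j$. Subtract the two identities. The offset $c$ cancels, and each of the two costs is preserved up to $\epsilon\norm{\bv A}_F^2$. So
\[
\frac{4h}{N}\sum_\ell\sum_{i\in S_\ell,\,j\in J_\ell}\sigma_iM_{ij}\sigma'_j\le2\epsilon\norm{\bv A}_F^2 .
\]
The blocks share no signs, so we can maximize them all at once.
\end{proof}

The dimension of the sketch enters through a simple form of the principle that a perturbed identity matrix has high rank (see \cite{Alon03}).

\begin{lemma}\label{lem:rank}
Let $\bv M\in\R^{K\times K}$ satisfy $\rank(\bv M+\bv I)\le r$, and let $J\subseteq[K]$. At most $4r/3$ indices $i\in J$ have $\sum_{j\in J}M_{ij}^2<1/4$.
\end{lemma}

\begin{proof}
Let $V$ be the set of these indices. The principal submatrix of $\bv M$ on $V$ has squared Frobenius norm at most $|V|/4$. It equals $-\bv I$ plus a matrix of rank at most $r$, so by the Eckart--Young theorem its squared Frobenius norm is at least $|V|-r$.
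\end{proof}

\subsection{Arbitrary Sketches}

We find large blocks by testing $\bv M$ on a sparse random sign vector. The next lemma says that such a test has at least a Gaussian tail, however the weight of a row is distributed. It is proved in Appendix~\ref{app:tail}.

\begin{lemma}\label{lem:tail}
Let $0<q\le1/4$. Let $\bv v$ have independent entries, equal to $1$ and $-1$ with probability $q/2$ each, and to $0$ otherwise. For every vector $\bv a$,
\[
\Pr\Big(|\ip{\bv a,\bv v}|\ge\tfrac19\norm{\bv a}_2\sqrt{q\ln(1/q)}\Big)\ge q/2 .
\]
\end{lemma}

\begin{lemma}\label{lem:nonlinear}
Let $1\le h\le k/2$ and $s\ge3\ln(64h)$ be integers, and let $K=4hs$. If $D(k,\epsilon)\le K/8$, then $\epsilon K=\Omega(\sqrt{h\ln(2h)})$.
\end{lemma}

\begin{proof}
Take $N=K$ and $\bv x_i=\bv y_i=\bv e_i\in\R^K$, so that $\norm{\bv A}_F^2=4K$. A sketch with at most $K/8$ columns has $\rank(\bv M+\bv I)\le K/8$. Set
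\[
q=\frac1{16h},\qquad\theta=\frac1{18}\sqrt{q\ln(1/q)}=\frac1{72}\sqrt{\frac{\ln(16h)}{h}} .
\]
We choose $h$ blocks one at a time. Each will use at most $s$ new rows and at most $s$ new columns, and will satisfy $\norm{\bv M}_{S_\ell,J_\ell}\ge s\theta/48$.

At every step, at most $K/4$ rows and $K/4$ columns have been used. Let $J$ be the set of unused columns. At least $K/2$ indices in $J$ are also unused as rows. By Lemma~\ref{lem:rank}, at least $K/2-K/6=K/3$ of these rows have norm at least $1/2$ on $J$.

Draw $\bv v$ as in Lemma~\ref{lem:tail} on the coordinates in $J$, and set its other coordinates to zero. Since $Kq=s/4$ and $s\ge3\ln(64h)$,
\[
\Pr(|\supp\bv v|>s)\le\binom Ksq^s\le(e/4)^s\le\frac1{64h}=\frac q4 .
\]
So for each of the rows $i$ just found, with probability at least $q/4$ we have both $|(\bv{Mv})_i|\ge\theta$ and $|\supp\bv v|\le s$. The expected number of rows for which this happens is at least $Kq/12=s/48$. Fix an outcome with at least that many. Let $J_\ell=\supp\bv v$, and let $S_\ell$ consist of $\lceil s/48\rceil$ of those rows. Then $\norm{\bv M}_{S_\ell,J_\ell}\ge\sum_{i\in S_\ell}|(\bv{Mv})_i|\ge s\theta/48$, as required.

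Lemma~\ref{lem:blocks} now gives $hs\theta/48\le2\epsilon K^2/h=8\epsilon Ks$. That is, $\epsilon K\ge h\theta/384=\Omega(\sqrt{h\ln(2h)})$.
\end{proof}

\subsection{Linear Sketches}

For linear sketches we can drop the condition $s\ge3\ln(64h)$. We keep the basis vectors on one side and put a discretized Gaussian cloud on the other. Larsen and Nelson \cite{LN16} also used basis vectors together with Gaussian vectors against linear maps, in the setting of distance preservation. The property of the cloud that we need is proved in Appendix~\ref{app:cloud}.

\begin{lemma}\label{lem:cloud}
Let $h$ divide $K$, and let $\mu_h=\E\max_{\ell\le h}|g_\ell|$ for independent standard Gaussians $g_\ell$. There are a multiple $N$ of $K$ and vectors $\bv y_1,\dots,\bv y_N\in\R^K$ with $\sum_j\norm{\bv y_j}_2^2\le2N$ and the following property. Suppose that each of $\bv w_1,\dots,\bv w_h\in\R^K$ is at distance at least $\rho>0$ from the span of its predecessors. Then $[N]$ has a partition into sets $J_1,\dots,J_h$ of size $N/h$ with
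\[
\sum_{\ell=1}^h\sum_{j\in J_\ell}|\ip{\bv w_\ell,\bv y_j}|\ge\frac{N\mu_h\rho}{2\sqrt K}.
\]
\end{lemma}

\begin{lemma}\label{lem:linear}
Let $1\le h\le k/2$ and $s\ge1$ be integers, and let $K=4hs$. If $\Dlin(k,\epsilon)\le K/8$, then $\epsilon K=\Omega(\sqrt{h\ln(2h)})$.
\end{lemma}

\begin{proof}
Take the $\bv y_j$ from Lemma~\ref{lem:cloud}, and let the $\bv x_i$ list each of $\bv e_1,\dots,\bv e_K$ exactly $N/K$ times. Then $\norm{\bv A}_F^2\le6N$. Let $\bv{AR}$ be a $(k,\epsilon)$-sketch with at most $K/8$ columns, and put $\bv E=\bv{RR}^\top-\bv I$. By linearity, $M_{ij}=\bv x_i^\top\bv{Ey}_j$.

We choose disjoint sets $I_1,\dots,I_h\subseteq[K]$ of size $s$, together with signs $\sigma_i$, so that each vector
\[
\bv w_\ell=\sum_{i\in I_\ell}\sigma_i\bv{Ee}_i
\]
is at distance at least $\sqrt s/2$ from the span of its predecessors. At step $\ell$, let $\bv\Pi$ project onto that span and put $\bv E'=\bv E(\bv I-\bv\Pi)$. The matrix $\bv E'+\bv I=\bv{RR}^\top(\bv I-\bv\Pi)+\bv\Pi$ has rank at most $K/8+h\le3K/8$. By Lemma~\ref{lem:rank}, at least $K/2$ rows of $\bv E'$ have norm at least $1/2$. Fewer than $K/4$ indices have been used, so we can take $I_\ell$ to be $s$ unused rows of this kind. With random signs, the signed sum of these rows has expected squared norm at least $s/4$. That sum is $(\bv I-\bv\Pi)\bv w_\ell$, so suitable signs exist.

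Let $J_1,\dots,J_h$ be the partition from Lemma~\ref{lem:cloud} with $\rho=\sqrt s/2$. Let $S_\ell$ index all copies of the vectors $\bv e_i$ with $i\in I_\ell$, so that $|S_\ell|=N/(4h)$. Giving each copy of $\bv e_i$ the sign $\sigma_i$ shows that
\[
\sum_\ell\norm{\bv M}_{S_\ell,J_\ell}\ge\frac NK\sum_\ell\sum_{j\in J_\ell}|\ip{\bv w_\ell,\bv y_j}|\ge\frac{N^2\mu_h\sqrt s}{4K\sqrt K}=\frac{N^2\mu_h}{8K\sqrt h}.
\]
By Lemma~\ref{lem:blocks}, the left side is at most $3\epsilon N^2/h$. Hence $\epsilon K\ge\mu_h\sqrt h/24$. The standard estimate $\mu_h=\Omega(\sqrt{\ln(2h)})$ finishes the proof.
\end{proof}

\subsection{Choosing the Parameters}

We first recall the reduction from distance preservation noted in \cite{MMR19}, adapted to allow an offset. Take the $k$ points of Fact~\ref{fact:jl} and duplicate one of them. A $k$-clustering of these $k+1$ rows merges a single pair, at a cost of half its squared distance. Merging the duplicates costs $0$, which forces $c=0$. So every $(k,\epsilon)$-sketch preserves all squared distances to within $1\pm\epsilon$. This shows that $D(k,\epsilon)\ge1$ always, and that
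\begin{equation}\label{eq:jl}
D(k,\epsilon)=\Omega\big(\epsilon^{-2}\log(2+\epsilon^2k)\big)\qquad\text{when }k\ge\epsilon^{-2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Since $D(k,\epsilon)\ge1$, we may assume that $\epsilon$ is below a small absolute constant. Choose $c_0>0$ so that the conclusions of Lemmas~\ref{lem:nonlinear} and~\ref{lem:linear} both imply $\epsilon K>c_0\sqrt{h\ln(2h)}$. For $1\le h\le k/2$, set
\[
X_h=\frac{c_0\sqrt{h\ln(2h)}}{\epsilon},\qquad s=\left\lfloor\frac{X_h}{4h}\right\rfloor,\qquad K=4hs .
\]
If $s\ge1$, then $X_h/2\le K\le X_h$. So whenever $s$ meets the requirement of one of the two lemmas, the corresponding dimension exceeds $K/8\ge X_h/16$.

For arbitrary sketches we need $s\ge3\ln(64h)$. This holds if $h\ln(2h)\le c_1\epsilon^{-2}$, for a small absolute constant $c_1$. The largest such $h\le k/2$ has $h\ln(2h)=\Omega(\min\{k\log k,\epsilon^{-2}\})$, which gives the first bound.

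For linear sketches we need only $s\ge1$, which holds if $h/\ln(2h)\le c_0^2/(16\epsilon^2)$. Take the largest such $h\le k/2$. If $h=\lfloor k/2\rfloor$, then $X_h=\Omega(\sqrt{k\log k}/\epsilon)$. Otherwise $h+1$ violates the condition, so $h=\Omega(\epsilon^{-2}\ln(2h))$. In that case $X_h=\Omega(\epsilon^{-2}\ln(2h))=\Omega(\epsilon^{-2}\log(1/\epsilon))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $k\le\epsilon^{-2}\log k$, then $k\le\sqrt{k\log k}/\epsilon\le\epsilon^{-2}\log k$, and Theorem~\ref{thm:hybrid} gives the upper bound. Otherwise $\epsilon^{-2}\log k$ is the smaller term, and Theorem~\ref{thm:oblivious} gives it.

The lower bound on $D$ follows from Theorem~\ref{thm:lower} when $k\le\epsilon^{-2}$, and from \eqref{eq:jl} when $k\ge\epsilon^{-2}$. The lower bound on $\Dlin$ follows from Theorem~\ref{thm:lower} when $k\le\epsilon^{-3}$, since then $\log(1/\epsilon)\ge\frac13\log k$. When $k\ge\epsilon^{-3}$ we have $\epsilon^2k\ge k^{1/3}$, and it follows from \eqref{eq:jl} and $\Dlin\ge D$.
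\end{proof}

\section{Open Questions}

The main case left open is that of nonlinear sketches with $k$ close to $\epsilon^{-2}$. At $k=\epsilon^{-2}$, linear sketches need $\Theta(\epsilon^{-2}\sqrt{\log(1/\epsilon)})$ dimensions, while our lower bound for arbitrary sketches is $\Omega(\epsilon^{-2})$. The proof of Lemma~\ref{lem:linear} uses linearity in an essential way. Can the methods of \cite{AK17,Jain26} give a nonlinear sketch that beats every linear one in this range?

It is also natural to ask for the optimal data dependent dimension for $k$-median. Our arguments rely on the quadratic identity \eqref{eq:cost} and do not apply there.

\appendix

\section{Tails of Sparse Sign Sums}\label{app:tail}

The proof uses the stopping time argument of Kahane and Hoffmann-J{\o}rgensen. It also uses L\'evy's inequality: for a sum $X$ of independent symmetric variables, with partial sums $X_i$ taken in any fixed order, $\Pr(\max_i|X_i|\ge\theta)\le2\Pr(|X|\ge\theta)$. Both can be found in \cite{LT91}.

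\begin{proof}[Proof of Lemma \ref{lem:tail}]
Assume $\bv a\ne\bv 0$. Put $X=\ip{\bv a,\bv v}$, $L=\ln(1/q)$ and $\theta=\norm{\bv a}_2\sqrt{qL}/9$. Suppose for contradiction that $\Pr(|X|\ge\theta)<q/2$.

Whatever the other coordinates are, one of the choices $v_j=\pm1$ makes $|X|\ge|a_j|$. So $|a_j|<\theta$ for all $j$. Let $X_i=\sum_{j\le i}a_jv_j$. For each $u\ge0$, apply L\'evy's inequality with the summands after $u$ placed first. This gives
\[
\Pr\Big(\max_{i>u}|X_i-X_u|\ge\theta\Big)\le q .
\]
Cut the walk $(X_i)$ each time it has moved at least $\theta$ from its position at the previous cut, starting from $X_0=0$. Let $\nu$ be the number of cuts. By independence, $\Pr(\nu\ge j)\le q^j$. Each completed piece has displacement at most $2\theta$, so $|X|\le(2\nu+1)\theta$. Define $\lambda$ by $e^{2\lambda\theta}=1/(2q)$. Then
\[
\E e^{\lambda X}\le e^{\lambda\theta}\sum_{j\ge0}q^j(2q)^{-j}=\sqrt{2/q}\le e^L .
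\]

On the other hand, $q\le1/4$ implies $L/4\le\lambda\theta\le L/2$. In particular $q\lambda^2a_j^2/2\le qL^2/8\le1$ for all $j$. Using $\cosh x\ge1+x^2/2$, and $1+x\ge e^{x/2}$ on $[0,1]$,
\[
\E e^{\lambda X}=\prod_j\big(1+q(\cosh(\lambda a_j)-1)\big)\ge\exp\left(\frac{q\lambda^2\norm{\bv a}_2^2}{4}\right)\ge\exp\left(\frac{qL^2\norm{\bv a}_2^2}{64\theta^2}\right)=e^{81L/64}.
\]
This contradicts the previous bound.
\end{proof}

\section{Discretizing the Gaussian Cloud}\label{app:cloud}

\begin{proof}[Proof of Lemma \ref{lem:cloud}]
Let $\bv g\sim N(0,\bv I_K)$. For orthonormal vectors $\bv o_1,\dots,\bv o_h$, let $\mathcal E_\ell$ be the event that $|\ip{\bv o_\ell,\bv g}|$ is the largest of the $h$ such values. Up to null sets, these events partition the probability space, and each has probability $1/h$. Define
\[
\psi_\ell(\bv w)=\E\big[\mathbf 1_{\mathcal E_\ell}\,|\ip{\bv w,\bv g}|\big].
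\]
This is a norm on $\R^K$, so $\psi_\ell(\bv w)\ge\kappa\norm{\bv w}_2$ for some $\kappa>0$. By rotation invariance, $\kappa$ can be taken to depend only on $K$ and $h$.

Negating the component of $\bv g$ orthogonal to $\bv o_\ell$ preserves the law of $\bv g$, the event $\mathcal E_\ell$, and $\ip{\bv o_\ell,\bv g}$. Therefore
\begin{equation}\label{eq:psi}
\psi_\ell(\bv w)\ge\E\big[\mathbf 1_{\mathcal E_\ell}\,\mathrm{sign}(\ip{\bv o_\ell,\bv g})\ip{\bv w,\bv g}\big]=\frac{\mu_h}{h}\ip{\bv w,\bv o_\ell}.
\end{equation}

Put $\eta=\min\{\kappa/2,1/3\}$. Empirical measures of Gaussian samples converge to the Gaussian in the quadratic Wasserstein distance. So there are a multiple $N$ of $K$, points $\bv z_1,\dots,\bv z_N$, and a coupling of $\bv g$ with a uniform index $U\in[N]$ such that $\E\norm{\bv g-\bv z_U}_2^2\le\eta^2$. These choices depend only on $K$ and $h$. We have $\E\norm{\bv z_U}_2^2\le(\sqrt K+1/3)^2\le2K$, so the vectors $\bv y_j=\bv z_j/\sqrt K$ satisfy $\sum_j\norm{\bv y_j}_2^2\le2N$.

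Now let $\bv w_1,\dots,\bv w_h$ be as in the lemma, and let $\bv o_1,\dots,\bv o_h$ be their Gram--Schmidt orthonormalization. Then $\ip{\bv w_\ell,\bv o_\ell}\ge\rho$. By the choice of $\eta$ and by \eqref{eq:psi},
\[
\E\big[\mathbf 1_{\mathcal E_\ell}\,|\ip{\bv w_\ell,\bv z_U}|\big]\ge\psi_\ell(\bv w_\ell)-\eta\norm{\bv w_\ell}_2\ge\frac12\psi_\ell(\bv w_\ell)\ge\frac{\mu_h\rho}{2h}.
\]
Let $\pi_{j\ell}=\Pr(\mathcal E_\ell\mid U=j)$. This nonnegative array has row sums $1$ and column sums $N/h$. Summing the last inequality over $\ell$ gives
\[
\sum_{j,\ell}\pi_{j\ell}\,|\ip{\bv w_\ell,\bv y_j}|\ge\frac{N\mu_h\rho}{2\sqrt K}.
\]
The nonnegative arrays with these integer margins form a transportation polytope, whose vertices are integral. The left side is linear in $\pi$, so it is at least as large at some vertex. That vertex is the required partition.
\end{proof}

\end{document}
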